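\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\cc{{\mathbb C}}
\def\kk{{\mathbb K}}
\def\zz{{\mathbb Z}}
\def\rr{{\mathbb R}}
\def\qq{{\mathbb Q}}
\def\pp{{\mathbb P}}
\def\ff{{\mathbb F}}
\def\CC{{\mathcal C}}
\def\cost{\operatorname{cost}}
\def\val{\operatorname{val}}
\def\ord{\operatorname{ord}}
\def\dv{\operatorname{div}}

\begin{document}

\title{The nef cone of the square of a very general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of large genus and let $\Delta$ be the
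diagonal of $C\times C$. We determine the whole nef cone of $C\times C$: a class
is nef exactly when it lies in the closed positive cone and has non-negative
degree on $\Delta$. In particular $\Delta$ is the only irreducible curve of
negative self-intersection. We first degenerate $C$ to a metric graph, which
turns the question into interpolation problems on $\pp^1\times\pp^1$ governed by
effective resistances. We then choose, for each boundary class, a graph for
which these problems can be solved exactly.
\end{abstract}
\maketitle

\section*{Introduction}

Let $C$ be a smooth complex projective curve of genus $g>1$. Write $f_1,f_2$ for
the classes of $\{p\}\times C$ and $C\times\{p\}$, and $\Delta$ for the diagonal.
If $C$ is very general, these classes span $N^1(C\times C)_\rr$. We say that
$D=(a-c)f_1+(b-c)f_2+c\Delta$ has {\em type} $(a,b,c)$, so that
\[
 D\cdot f_2=a,\qquad D\cdot f_1=b,\qquad D^2=2(ab-gc^2),\qquad
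 D\cdot\Delta=a+b-2gc.
\]
Our aim is to decide which of these classes are nef.

The plane $a=b$ is the N\'eron--Severi space of the symmetric square $C^{(2)}$.
There the answer is predicted by the Kouvidakis conjecture, which motivated the
study of semiample classes by Artebani, Laface and Pirola~\cite{ALP}. It holds
when $g$ is a square~\cite{Ko}. For $g\geq10$ it follows by~\cite{CK,Ro} from
Nagata's conjecture, recently proved by OpenAI~\cite{O1}. Much less is known
outside this plane. Vojta~\cite{Vo} and Rabindranath~\cite{Ra} constructed nef
classes of positive square. Fulger and Murayama~\cite{FM} proved that the class
of type $(1,g,-1)$ is nef for very general $C$ of genus $g\geq3$, and asked whether
the same holds for all positive $a,b$ with $ab=g$ and $c=-1$. Behind these
problems lies the question, usually attributed to Koll\'ar, whether $\Delta$ is the
only negative curve when $C$ is very general of large genus
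(see~\cite[\S1.5]{La} and~\cite{Ra}). We answer it affirmatively.

\begin{introthm}\label{main}
There is an integer $g_0$ such that, for a very general complex curve $C$ of genus
$g\geq g_0$, the class of type $(a,b,c)$ on $C\times C$ is nef if and only if
\[
 a,b\geq0,\qquad ab\geq gc^2,\qquad a+b\geq 2gc.
\]
Moreover $\Delta$ is the only irreducible curve of negative self-intersection.
\end{introthm}

Thus the nef cone is round, apart from one flat face whose edges have the
irrational types $(g\pm\sqrt{g^2-g},\,g\mp\sqrt{g^2-g},\,1)$. We have not
computed $g_0$, and small genera remain open. The content of the theorem is that
the square zero class
\[
 D_n\ \text{ of type }\ (gn^2,1,n)
\]
is nef whenever its {\em slope} $n$ satisfies $n\geq n_+:=1+\sqrt{1-1/g}$ or
$n\leq-1/\sqrt g$. One ingredient is the following interpolation theorem, where
$|P|$ denotes area.

\begin{introthm}\label{fill}
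For every $r$ there is $\gamma_r>0$ with the following property. Let $P\subset\rr^2$
be a convex polygon with at most $r$ vertices containing a translate of
$[0,\omega]^2$, let $0<\mu\leq\gamma_r\omega$ and $w\mu=2|P|$. Let $\xi,\eta$ be very
general local coordinates at a very general point of $(\cc^*)^2$. Then the Laurent
polynomials with exponents in $MP$ whose Taylor series only involve monomials
$\xi^i\eta^j$ with $i/w+j/\mu\geq M$ form a space of dimension $o(M^2)$.
\end{introthm}

For triangles this is essentially the method of~\cite{O1,O2}, as explained
in~\cite{Te,It}. We take from there the degeneration to a Tate curve and the
compression of polygons. What we add is a step which removes one vertex at a time.

Section~\ref{cond} collects some tools, and Theorem~\ref{fill} is proved in
Section~\ref{poly}. Section~\ref{graph} extends the nodal degeneration
of~\cite{CK,Ro} to metric graphs. It attaches an interpolation problem to each
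vertex, and the edge lengths become free parameters. We solve these problems for
most positive slopes in Section~\ref{pos}, for slopes close to $2$ and $3$ (including
the edges of the flat face) in Section~\ref{near}, and for negative slopes in
Section~\ref{neg}, which ends with the proof of Theorem~\ref{main}.
Section~\ref{exa} gives some consequences.

\section{Interpolation conditions}\label{cond}

A {\em condition} at a smooth point of a surface consists of local coordinates
$(\xi,\eta)$ and a convex polygonal region $\mathcal N\subseteq\rr_{\geq0}^2$ with
bounded complement. Its {\em cost} is twice the area of the complement, and it
lies {\em along} the arc $\eta=0$. A function $f$ satisfies it at {\em level} $M$,
and the $\qq$-divisor $\dv(f)/M$ satisfies it, if the exponents of $f$ lie in
$M\mathcal N$. The {\em $(w,\mu)$-condition} is given by $i/w+j/\mu\geq1$. If
$w\geq\mu$, it depends only on the arc, modulo terms of order $\geq w/\mu$. On a
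ruled surface $\xi$ is always a coordinate on the base, and the
$(\lambda,1)$-condition is called {\em parabolic of slope} $\lambda$.

\begin{definition}
A finite set $\CC$ of conditions {\em fills} a convex polygon $P$ if
$\cost\CC=2|P|$ and the Laurent polynomials with exponents in $MP$ satisfying
$\CC$ at level $M$ form a space of dimension $o(M^2)$. A set $\CC$ of conditions
with rational data on a geometrically ruled surface over $\pp^1$ is {\em exact} if
the same bound holds for the sections of $ML$, where $L$ is the $\qq$-class with
degree one on the fibres and $L^2=\cost\CC$.
\end{definition}

Here $M$ is sufficiently divisible. From now on we divide all exponents, degrees
and orders by $M$ and omit it. The following remarks will be used constantly.

\smallskip
(a) Dimensions can only increase in a limit. Hence the very general member of an
irreducible family of conditions fills, or is exact, as soon as some
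specialization with the same cost does. For instance $N$ points of multiplicity
$\mu$ colliding along a smooth arc specialize to the $(N\mu,\mu)$-condition along it.

(b) An elementary transformation $\eta=\xi\eta'$ shears the exponents. After
removing fixed fibres, it preserves the sections and the difference between $L^2$
and the cost, so it preserves exactness. It lowers a parabolic slope
$\lambda\geq1$ by one. It replaces a slope $\lambda\leq1$ by $1-\lambda$, and a
multiplicity $\mu\leq 1$ by $1-\mu$, at the point $\eta'=\infty$.

(c) Let $T_\lambda$ denote the trapezoid $0\leq j\leq1$,
$0\leq i\leq\alpha-\lambda j$, with $\alpha$ determined by the cost at hand. If
$0\leq\lambda\leq\cost\CC$, then $\CC$ fills $T_\lambda$ if and only if it becomes
exact on $\pp^1\times\pp^1$ after adding the parabolic condition of slope $\lambda$
at $(\infty,\infty)$ along $y=\infty$. Two parabolic conditions of equal slope, at
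$(0,0)$ along $y=0$ and at $(\infty,\infty)$ along $y=\infty$, are exact.

\smallskip
The next lemma is a form of the cutting method of~\cite{Du}.

\begin{lemma}\label{cut}
Let $\ell(i,j)=ui+u'j$ and let $\CC$ fill $P'=P\cap\{\ell\leq\alpha\}\neq P$. Let
$\CC_t$ be conditions which tend to $\CC$ in the coordinates $(x/t^u,y/t^{u'})$ as
$t\to0$. Then every limit of polynomials with exponents in $P$ satisfying $\CC_t$ has
its exponents in $\{\ell\geq\alpha\}$.
\end{lemma}
\begin{proof}
No $f'\neq0$ satisfying $\CC$ has all its exponents in $P\cap\{\ell<\alpha\}$.
Indeed the polynomials with exponents in $P$ satisfying $\CC$ grow quadratically,
because $2|P|>\cost\CC$. Multiplying them by powers of $f'$, in a large fixed
proportion, would give quadratic growth in $P'$.

Now let $f_t\to f\neq0$. Along a subsequence a scalar multiple of
$f_t(t^ux,t^{u'}y)$ tends to some $f'\neq0$ satisfying $\CC$. Comparing coefficients,
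$\ell(\beta')\leq\ell(\beta)$ for all exponents $\beta'$ of $f'$ and $\beta$ of $f$.
\end{proof}

Thus, if a line cuts $P$ into two pieces which are filled by $\CC$ and $\CC'$, then
$\CC'$ and a very general torus translate of $\CC$ fill $P$. Conditions which fill
$T_\lambda$, with $\lambda\geq 0$, specialize under $(x,y)\mapsto(tx,t^\lambda y)$ to a parabolic
condition of slope $\lambda$, up to a fixed fibre. The first step of the proof also
shows that, if $\CC$ is exact, every effective $\qq$-divisor $Z$ of fibre degree one
satisfying $\CC$ has $Z^2\geq\cost\CC$.

The following is the usual semistability criterion for parabolic bundles.

\begin{lemma}\label{par}
Parabolic conditions of rational slopes $\lambda_e$ on distinct fibres are exact if
every section $\sigma$, having contact $c_e\in[0,\infty]$ with their arcs, satisfies
\[
 \sum_e\bigl(2\min(c_e,\lambda_e)-\lambda_e\bigr)\leq\sigma^2.
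\]
\end{lemma}
\begin{proof}
Pull back to a Galois cover of $\pp^1$ on which the slopes become integers, and
remove the conditions by elementary transformations. A negative section of the new
surface would be unique, hence Galois invariant, and it would descend to a section
violating the inequality. So there is none, and the class with fibre degree one and
square zero is nef and not big.
\end{proof}

\begin{lemma}\label{cone}
Let $V_t$ be a holomorphic family of spaces of sections, and $G_t=0$ a family of
irreducible curves, such that $\dim(V_t\cap(G_t^j))$ does not depend on $t$ for any $j$. If
we use $z=G_t/t$ as a coordinate normal to the curve, then $V_t$ tends to
$\bigoplus_jz^jW_j$, where $W_j$ consists of the restrictions to $G_0=0$ of the $f$
with $G_0^jf\in V_0$.
\end{lemma}
\begin{proof}
Take a holomorphic basis adapted to the filtration and divide each element
$G_t^jf_t$ by $t^j$.
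\end{proof}

We call $W_j$ the $j$-th {\em row}. Suppose that $W_j$ consists of polynomials of
degree $\leq\ell(j)$ in a coordinate of the curve, times a fixed factor depending on
$j$. Rescaling this coordinate at a point where the factors are units, we reach a
space with exponents in the polygon $0\leq i\leq\ell(j)$. We then say that the rows
have length $\ell(j)$.

\section{Filling polygons}\label{poly}

Write $P\rightsquigarrow P'$ if $|P|=|P'|$ and the space with exponents in $P$
degenerates, by local changes of coordinates and limits, into the one with exponents
in $P'$. If a very general $(w,\mu)$-condition with $w\geq\mu$ fills $P'$, it then
fills $P$. This applies to the action of ${\rm GL}_2(\zz)$. It also applies if $P'$
is obtained by sliding all vertical chords onto the horizontal axis, as one sees by
putting $y=1+ty'$, and likewise for horizontal chords.

To {\em compress} $P$ along a primitive vector, we make that vector vertical and
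slide the chords, first vertically and then horizontally. The result is a
{\em lower} polygon, that is one of the form $0\leq j\leq H$, $0\leq i\leq\ell(j)$ with $\ell$
non-increasing. Here $\ell(j)$ is the width of the set of chords of length $\geq j$.
The space of a lower polygon is invariant under translations of $\cc^2$. A triangle
of horizontal width $w$ and area $w\mu/2$ compresses vertically to the triangle
$\nabla(w,\mu)$ with vertices $(0,0),(w,0),(0,\mu)$, which is filled by the
$(w,\mu)$-condition at the origin.

\begin{lemma}\label{theta}
Let $E=\cc^*/q^\zz$ and $0<u<1$. As $q\to0^+$, the space of functions on $E$ with
poles of orders at most $d_1$ at $1$ and $d_2$ at $q^{-u}$ tends into the span of
$\zeta^i/(1-\zeta)^{d_1}$ with $-ud_2\leq i\leq d_1+(1-u)d_2$.
\end{lemma}
\begin{proof}
Let $\vartheta(\zeta)=\prod_{k\geq0}(1-q^k\zeta)(1-q^{k+1}/\zeta)$ and $d=d_1+d_2$.
The functions are $\sum c_i\zeta^i/\vartheta(\zeta)^{d_1}\vartheta(q^u\zeta)^{d_2}$
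with $c_{i+d}=(-1)^dq^{i+ud_2}c_i$. The denominator tends to $(1-\zeta)^{d_1}$, and in
each class modulo $d$ the dominant indices lie in the stated interval.
\end{proof}

The denominators disappear after rescaling $\zeta$.

\begin{lemma}\label{tri}
If $w\geq\frac32H$ and $\mu\leq H/2$, a very general $(wH/\mu,\mu)$-condition fills
$\nabla(w,H)$.
\end{lemma}
\begin{proof}
Embed $E$ as a Weierstrass cubic $G=0$, with $q^{-u}$ at infinity. Give $x,y$ the
weights $1,w/H$, so that $G$ has weight $2w/H$. The elements of the $j$-th row have
weight at most $w(1-2j/H)$, hence a pole of at most twice this order. By
Lemmas~\ref{cone} and~\ref{theta}, $\nabla(w,H)$ degenerates to the triangle with
vertices $(-2uw,0)$, $(2(1-u)w,0)$, $(0,H/2)$. Choosing $u$ and an integral shear, we
can give it any horizontal width $\geq2w$, in particular $wH/\mu$. Now compress.
\end{proof}

Call a lower polygon {\em flat} if its width is at least twice its height and its
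vertices off the axes satisfy $i\geq2j$.

\begin{lemma}\label{step}
Let $P$ be flat, with $r\geq1$ vertices off the axes and with $(\omega,\omega)\neq(0,0)$ on its
boundary. Then $P\rightsquigarrow P'$, where $P'$ is flat, has at most $r-1$ vertices
off the axes and contains $[0,\omega/4]^2$.
\end{lemma}
\begin{proof}
Let $0<u<1/2$ and let $x,y$ be functions of degree two on $E$, with a double pole at
$1$ and at $q^{-u}$ respectively. Their polar divisors are not linearly equivalent, so
they map $E$ birationally onto a curve $G=0$ of bidegree $(2,2)$. The curve misses
$(\infty,\infty)$, so $x^2y^2$ occurs in $G$. If $G^jf$ has exponents in $P$, those of
$f$ therefore lie in $(P-(2j,2j))\cap\rr_{\geq0}^2$, and $j\leq\omega/2$. Let $X(j)$ and
$Y(j)$ be the width and the height of this polygon. Lemmas~\ref{cone}
and~\ref{theta} give
\[
 P\rightsquigarrow Q=\{0\leq j\leq\omega/2,\ \ -2uY(j)\leq i\leq 2X(j)+2(1-u)Y(j)\}.
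\]
The areas agree, as one sees by cutting $P$ along $i=j$.

All vertices $(i_s,j_s)$ of $P$ off the axes lie below $i=j$. Hence $Y$ is affine, with
slope $\leq-2$. So the left side of $Q$ is a segment, and varying $u$ shears $Q$.
Together with integral shears we obtain every real shear.

Let $R_0,\dots,R_{r+1}$ be the vertices of $Q$, counterclockwise from the right end of
the base to the top of the left side. For $1\leq s\leq r$ the height of $R_s$ is $j_s/2$.
Choose the shear so that $R_0R_2$ is vertical. As the rows decrease in length, the
part of $Q$ to the left of $R_0R_2$ already rests on the base. Vertical compression
thus keeps the row lengths above $R_2$ and makes them affine below $R_2$. The
remaining vertices off the axes have height $j_s/2$ and abscissa at least
$2X(j_s/2)=2(i_s-j_s)\geq2j_s$, for $2\leq s\leq r$. The new polygon has height
$\omega/2$ and width at least $4\omega$.
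\end{proof}

\begin{proof}[Proof of Theorem~\ref{fill}]
After a compression, $P$ is a lower polygon containing $[0,\omega]^2$, with at most $r$
vertices $(i,j)$ off the axes. Choose an integer $q\in[4,6r+4]$ such that no ratio
$i/j$ lies in $(q-2,q+4)$. A longest chord of direction $(q,1)$ joins the origin to a
point $(qH,H)$, with $H\geq\omega/q$. A vertex with $i/j\geq q+4$ has $i\geq qH$, and
one with $i/j\leq q-2$ has $j\geq H$. In both cases $|i-qj|\geq2H$. Hence compression
along $(q,1)$ gives a flat polygon of height $H$, which contains $[0,H/2]^2$ and has at
most $r$ vertices off the axes. Apply Lemma~\ref{step} at most $r$ times, and then
Lemma~\ref{tri}. We can take $\gamma_r=4^{-r-1}/(6r+4)$.
\end{proof}

All the polygons filled below have at most ten vertices, and we put $\gamma=\gamma_{10}$.

\section{Degeneration to a graph}\label{graph}

From now on $n$ is rational and $m=n-1$.

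\begin{definition}
Let $n\geq1$ and $0<F\leq1$, or $n>0$ and $F=1$. Write $mF=k+\mu$ with $k\in\zz$ and
$0\leq\mu<1$, and put $\lambda=1+k/F$. The {\em corner} of size $n$ and {\em weight} $F$
at a point of a product of curves is the condition
\[
 i+\lambda j\geq\lambda,\qquad i+(\lambda+1/F)j\geq n,
\]
where $\xi,\eta$ are coordinates on the two factors. Its vertices are $(0,1)$,
$(\lambda(1-\mu),\mu)$ and $(n,0)$, and its cost is $n-\mu(1-\mu)/F$.
\end{definition}

The corner depends continuously on $F$. If $mF\in\zz$ it is parabolic of slope $n$. If
$0<mF<1$, one elementary transformation turns it into an $(m,mF)$-condition.

Let $\Gamma$ be a connected metric graph without bridges. If an edge $e$ has length
$\ell_e$ and the effective resistance between its ends in $\Gamma\setminus e$ is $R_e$, put
$F_e=\ell_e/(\ell_e+R_e)$. By Kirchhoff's theorem $\tau_e=1-F_e$ is the probability that
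$e$ lies in a spanning tree, when a tree has weight $\prod1/\ell_{e'}$. Hence $\sum F_e$
is the genus of $\Gamma$, and as the lengths vary the vectors $(\tau_e)$ are dense in
the spanning tree polytope. Following the description of this polytope
in~\cite{Ed}, we call rational weights $F_e\in(0,1]$ on a graph {\em admissible} if for
every non-empty set $S$ of vertices
\begin{equation}\label{adm}
 \tau(S):=\sum_{e\text{ with both ends in }S}\tau_e\ \leq\ |S|-1,
\end{equation}
with equality for the set of all vertices.

We call the metric {\em generic} if the lengths are rational and, for each $e$, the
current through $\Gamma\setminus e$ between the ends of $e$ is non-zero on all other
edges of the block (maximal $2$-connected subgraph) of $e$. Two edges of a block lie
on a cycle, and the edges off this cycle can be made very long. So these currents do
not vanish identically, and generic metrics are dense.

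Let $\kk$ be the completed field of Puiseux series. Let $C$ be a curve over $\kk$ with a
semistable model whose metric graph $\Gamma$ has no bridges and is generic. Denote by
$C_v$ the normalized components of the special fibre, by $p_e\in C_v$ the point of a
half-edge $e$ at $v$, and by $\bar e$ the opposite half-edge. Fix $o\in C(\kk)$ reducing
to a smooth point of a component $C_{v_0}$.

\begin{proposition}\label{red}
Assume that $n\geq1$, or that $n<0$ and all edges are loops. Let $Z$ be an effective
$\qq$-divisor which is $\qq$-linearly equivalent to
\[
 Z_0=n\Delta+(a-n)(\{o\}\times C)+(1-n)(C\times\{o\}).
\]
Then there are effective $\qq$-divisors $Z_v$ of type $(a_v,1,n)$ on $C_v\times C_v$,
equal to the reduction of $Z$ away from the fibres over the $p_e$, with the following
properties. For each half-edge $e$ at $v$, $Z_v$ satisfies the corner of size $|n|$ and
weight $F_e$, at $(p_e,p_e)$ if $n\geq1$ and at $(p_e,p_{\bar e})$ if $n<0$. If $\CC_v$ is
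the set of these corners, then
\[
 \sum_v\,(Z_v^2-\cost\CC_v)=Z^2.
\]
\end{proposition}
\begin{proof}
Write $Z-Z_0=\dv(s)$, omitting the level, and let $\varphi=\val(s)$ on
$\Gamma\times\Gamma$. This is a continuous piecewise affine function. Its directional
derivatives at a rational point are the monomial valuations of the reduction of $s$
there. Over two open edges, with annulus coordinates $\xi,\eta$ of valuations $u,t$, the
function $s$ is a convergent Laurent series, after multiplication by $(\xi-\eta)^n$ if the
edges coincide. So $\varphi$, respectively $\varphi+n\min(u,t)$, is concave on each square.

Let $\rho$ be the effective resistance and put
\[
 \psi_v(y)=\tfrac{1-n}2\bigl(\rho(v_0,v)+\rho(y,v)-\rho(v_0,y)\bigr),\qquad
 \varphi_v(x,y)=\varphi(x,y)+\psi_v(y).
\]
Define the Laplacian as minus the sum of the outgoing slopes. That of $\psi_v$ is
$(1-n)(\delta_{v_0}-\delta_v)$, see~\cite{BF}. By the slope formula~\cite{BPR}, the
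Laplacian of $\varphi_v(x,\cdot)$ is at least $-n\delta_x-(1-n)\delta_v$.

\smallskip
{\em The divisors.} Let $Z'_v$ be the sum of the divisor of the reduction of $s$ at
$(v,v)$, of the reduction of $Z_0$, and of the fibres $C_v\times\{p_e\}$ with
coefficients the outgoing slopes $\partial_e\psi_v$. It has type $(n,1,n)$ if $v\neq v_0$
and $(a,1,n)$ if $v=v_0$. Its coefficients along $C_v\times\{p_e\}$ are the outgoing
slopes of $\varphi_v(v,\cdot)$ at $v$. They are non-negative, because this function is
superharmonic off $v$ and so is minimal at $v$. Thus $Z'_v$ is effective away from the
fibres $\{p_e\}\times C_v$.

\smallskip
{\em A concave function.} Fix an edge $e=[0,\ell]$ from $v$ to $v'$, and put $F=F_e$ and
$L=\ell/F$. Send a unit current along $e$ and back through $\Gamma\setminus e$. Its
potential is a harmonic map $h$ from the block of $e$ to $\rr/L\zz$, which is the identity
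on $e$, and $h^{-1}([0,\ell])=e$. Let $G$ be the continuous function on $\rr$ which vanishes
at $0$ and has slope $k$ on $[kL,(k+1)L]$. On $[0,\ell]\times\rr$ define
\[
 \Phi(u,t)=\sum_{h(y)=t}|h'(y)|\,\varphi_v(u,y)-nG(t-u)-(1-n)G(t).
\]
The weights $|h'(y)|$ add up to one, and $\Phi$ extends continuously to the values of $t$
taken at vertices. We claim that $\Phi(u,\lambda u)$ is concave for rational $\lambda$.

By the concavity on squares, we only need to consider $\lambda\neq 0$ and a time $0<u<\ell$ at which
the level set passes through a vertex $w$. The reduction of $s$ at $(u,w)$ has the form
$\sum_i\xi^is_i$, with $s_i$ rational on $C_w$. Pick $i$ with $s_i\neq0$ and, for each
half-edge $e'$ at $w$, put $o_{e'}=\ord_{p_{e'}}s_i+\partial_{e'}\psi_v$. Since
$\dv(s_i)$ has degree zero, $\sum o_{e'}$ is at most $1-n$ if $w=v$, and at most $0$
otherwise. If $e'$ leaves the block, it leads to a subgraph attached only at $w$, on which
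$\varphi_v(u,\cdot)$ is superharmonic. Hence $o_{e'}\geq\partial_{e'}\varphi_v(u,\cdot)\geq0$,
and we may drop these terms.

The forward derivative of the summand on an outgoing edge $e'$ is at most
$|h'|i+|\lambda|o_{e'}$. The derivative backwards in time on an incoming edge is at most
$-|h'|i+|\lambda|o_{e'}$. As the incoming and outgoing currents agree, the jump of the
derivative caused by $w$ is at most $|\lambda|\sum o_{e'}$. For $w=v$ the term $-(1-n)G(t)$ adds
$-(1-n)|\lambda|$. So all jumps are non-positive, which proves the claim.

\smallskip
{\em The corners.} For $k\in\zz$ put $\lambda_k=1+k/F$. Then
\[
 \Phi(0,0)=\varphi_v(v,v),\qquad
 \Phi(\ell,\lambda_k\ell)=\varphi_v(v',v')-\tbinom k2L+mk\ell.
\]
Let $\val_\lambda$ be the monomial valuation with weights $(1,\lambda)$ at $(p_e,p_e)$. For
$\lambda\geq0$ the initial slope of $\Phi(u,\lambda u)$ is $\val_\lambda(Z'_v)-n$. Concavity
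gives
\[
 \val_{\lambda_k}(Z'_v)\geq\kappa_e+mk-\tbinom k2/F,\qquad
 \kappa_e:=n+\frac{\varphi_v(v',v')-\varphi_v(v,v)}{\ell}.
\]
Let $n\geq1$ and $mF=k+\mu$ as in the definition. Subtract the fibre $\{p_e\}\times C_v$
from $Z'_v$ with coefficient $b_e=\kappa_e+mk-\binom k2/F-\lambda_k$, for each $e$, and call
the result $Z_v$. The inequalities for $k$ and $k+1$ become those of the corner. Since the
fibre degree is one, they also force $Z_v$ to be effective.

From $\rho(v,v')=\ell(1-F)$ we get $\kappa_e+\kappa_{\bar e}=2n-m(1-F)$, and then
\[
 b_e+b_{\bar e}+n-\mu(1-\mu)/F=n+nmF.
\]
Let $g'=\sum F_e$ be the genus of $\Gamma$. Summing over the edges we obtain
$\sum_v(a_v-\frac12\cost\CC_v)=a-n^2g'$. As $Z_v^2=2a_v-2g(C_v)n^2$, this is the stated
identity.

If $n<0$, then $F=1$ and $\lambda_k,\lambda_{k+1}\leq0$. For $\lambda\leq0$ the initial
slope is $\val'_{|\lambda|}(Z'_v)-|\lambda|-n$, where $\val'$ is taken at $(p_e,p_{\bar e})$.
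Replacing $b_e$ by $b_e-|n|$ we get the corner of size $|n|$. Its cost exceeds
$n-\mu(1-\mu)$ by $2|n|$, so the identity is unchanged.
\end{proof}

In what follows ``$D_n$ is nef'' refers to a very general curve of genus $g$. Suppose that
$D_n$ is not nef. It is pseudoeffective with $D_n^2=0$, so the positive part of its
Zariski decomposition has positive square, and $D_n$ is big. Then some rational class of
type $(a,1,n)$ with negative square is big, and by semicontinuity it is big on every curve
of genus $g$. It can thus be represented by a divisor $Z$ as in Proposition~\ref{red}.

\begin{corollary}\label{crit}
The class $D_n$ is nef in each of the following cases.
\begin{enumerate}
\item $n\geq1$ and there is a graph of genus $g$ with admissible weights such that, at each
vertex, the corners of size $n$ of its half-edges are exact when placed at very general points
of the diagonal of $\pp^1\times\pp^1$.
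\item $n<0$ and the corners of size $|n|$ and weight $1$ at the points $(p_i,q_i)$ and $(q_i,p_i)$ are
exact, for very general $p_1,q_1,\dots,p_g,q_g\in\pp^1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take rational components with very general nodes, and generic lengths whose weights are
close to the given ones. If $D_n$ is not nef, the proposition gives
$\sum(Z_v^2-\cost\CC_v)=Z^2<0$, with $Z^2$ independent of the lengths. Adding small multiples of fibres, we may assume
that the $Z_v$ satisfy the corners with the given weights and that the sum is still negative.
This contradicts exactness.
\end{proof}

\section{Positive slopes}\label{pos}

In this section $n>2$, and all corners have size $n$ and lie on the diagonal of
$\pp^1\times\pp^1$. The first lemma rests on Thurston's contraction argument for quadratic
differentials~\cite{DH}.

\begin{lemma}\label{even}
An even number of parabolic corners at very general points is exact.
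\end{lemma}
\begin{proof}
We check Lemma~\ref{par} for the graph of a map $f$ of degree $d$. The case $d=0$ is clear, so
let $d\geq1$. Then $c_e$ is the local degree of $f$ at $p_e$ if $f(p_e)=p_e$, and zero otherwise.
Put $I=\{e:c_e\geq2\}$. We claim that $\sum_Ic_e\leq2d+1$.

If not, there is a non-zero section $\sigma$ of $K\otimes f^*K(\sum_Ic_ep_e)$, where $K$ is the
canonical bundle of $\pp^1$. As the points are very general, every first order motion $(\dot p_e)$
is followed by a deformation $\dot f\in H^0(f^*K^{-1})$ with $\dot f\equiv\dot p_e(1-f')$ modulo
$(x-p_e)^{c_e}$. The residue theorem for $\sigma\dot f$ shows that $\sigma$ and $\sigma f'$ have the
same residue at each $p_e$. The quadratic differential $Q=\sigma\,df$ and its trace $f_*Q$ have
at most simple poles, at the $p_e$, with residues those of $\sigma f'$ and of $\sigma$ respectively.
Hence $f_*Q=Q$. Equality in $\int|f_*Q|\leq\int|Q|$ makes the meromorphic function $Q/f^*Q$ real,
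hence constant. But for $e\in I$ the order of $f^*Q$ at $p_e$ is
$c_e(\ord Q+2)-2>\ord Q$. This proves the claim.

With $c'_e=\max(c_e,2)$, the left side of the inequality in Lemma~\ref{par} is at most
$\sum_Ic_e-\sum_e|c'_e-n|$. If $\sum_Ic_e=2d+1$, then $\sum c'_e$ is odd, so the $c'_e$ are not all
equal and $\sum|c'_e-n|\geq1$. In every case the left side is at most $2d$.
\end{proof}

Let $s\geq3$ be an integer for which $\theta=|n-s|$ is minimal, and let $\Lambda>1$. A set $\CC$ of
conditions at finite points, of cost at least $|2-\Lambda|$, is {\em $\Lambda$-exact} if it becomes exact after
adding the parabolic condition of slope $\Lambda$ at $(\infty,\infty)$ along $y=sx$. The valuation of this
condition takes the values $-1,-1,\Lambda-2$ on $x,y,y-sx$. Hence $\CC$ is $\Lambda$-exact if and only if it fills
$T_{2-\Lambda}$ in the coordinates $(x,y-sx)$.

\begin{lemma}\label{glue}
Let $\CC$ be $\Lambda$-exact and $\CC'$ be $\Lambda'$-exact, with $\Lambda+\Lambda'=4-2\theta$. Then the
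images of $\CC$ under $(\alpha x,\alpha y)$ and of $\CC'$ under $(\alpha'/x,\alpha'/y)$, together with two suitable parabolic
corners, are exact for very general $\alpha,\alpha'$.
\end{lemma}
\begin{proof}
Put the two corners over $1$ and $\zeta$, where $\zeta^{s-1}=1\neq\zeta$. After $s$ elementary
transformations at each of them we have $\pp^1\times\pp^1$ with fibre coordinate
\[
 w=\frac{y-1}{y-\zeta}\Bigl(\frac{x-\zeta}{x-1}\Bigr)^s-1,
\]
and two parabolic conditions of slope $\theta$, along $w=-1$ and $w=\infty$. The function $w$ vanishes at
$(0,0)$, with linear part proportional to $y-sx$. The same holds at $(\infty,\infty)$ in the coordinates
$1/x,1/y$.

Take $\alpha=t^{1/(\Lambda-1)}$ and $\alpha'=t^{-1/(\Lambda'-1)}$, use the coordinates $(x,w/t)$, and let $t\to0$.
By Lemma~\ref{cut}, the conditions $\CC$ and $\CC'$ remove the trapezoids $T_{2-\Lambda}$ and
$T_{2-\Lambda'}$ from the two ends of the rectangle of exponents. What is left has area $\theta$, so its
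$j$-th row has length $2\theta j$. The two parabolic conditions move to $w/t=\infty$ and make this row divisible
by $((x-1)(x-\zeta))^{\theta j}$. So each row has dimension at most one.
\end{proof}

Call a weight $F$ {\em special} if $\Lambda=\mu(1-\mu)/F$ satisfies $1<\Lambda<\min(2,m)$, where $\mu$ is the
fractional part of $mF$.

\begin{lemma}\label{special}
Two corners of the same special weight and six parabolic corners, at very general points, are exact.
\end{lemma}
\begin{proof}
Let $\CC$ consist of one special and one parabolic corner. We first show that $\CC$ is $\Lambda$-exact. Move the
corners to $(0,0)$ and $(\infty,\infty)$, and the extra condition of slope $\Lambda$ to $(1,1)$. The total cost is
$2n$, and the exponents lie in the triangle spanned by the three vertices of the special corner. Its longest row
has length $\Lambda$. If $f=(x-1)^if'$, only the rows of length $\geq i$ occur, so the exponents of $f'(1,y)$ lie
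in an interval of length $1-i/\Lambda$. The extra condition makes $f'(1,y)$ vanish to this order at $y=1$. So
each $i$ contributes at most one dimension.

Put $\Lambda'=4-2\theta-\Lambda$. Either $\theta\leq1/2$ or $\theta=2-m$, so $\Lambda'>1$. The parabolic condition of
slope $\Lambda'$ at the origin along $y=x/s$ is $\Lambda'$-exact, by remark~(c) with fibre coordinate
$(sy-x)/(y-sx)$. Glue it to $\CC$ by Lemma~\ref{glue}. Its image is the parabolic condition at $(\infty,\infty)$ along
$y=sx$, so one special and three parabolic corners form a $\Lambda'$-exact set. Now glue this set to a second copy
of $\CC$.
\end{proof}

\begin{proposition}\label{posprop}
For each $\epsilon_0>0$ there is $A\geq1$ such that $D_n$ is nef whenever $g\geq A$, $n\geq2+A/g$ and
$|n-3|\geq\epsilon_0$.
\end{proposition}
\begin{proof}
Assume $\epsilon_0\leq1/5$. Put $k=1$ if $m<2$ and $k=\lceil0.55m\rceil$ if $m>2$, and let $\tau=1-k/m$. Then
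$0<\tau\leq1/2-\epsilon_0/4$. Edges of weight $1-\tau$ have parabolic corners; we call them plain.

There is $\iota\geq\iota_0\min(1,m-1)$, with $\iota_0>0$ depending only on $\epsilon_0$, such that the sums of three
special weights in $[\iota,2\tau]$ contain all rational numbers of an interval of length $\iota$. Indeed for $m>100$
we can use all $F\in[1/7,1/5]$ with $\mu\in[0.3,0.7]$. For $m\leq100$ all weights with
$\max(0,m-2)<m^2F<m-1$ are special, since then $\Lambda=m-m^2F$. They are at most $2\tau$ if $m<2$ or $m\geq3.6$,
and in the remaining case their range starts at $\tau/m$.

Let $r=\lceil3/\iota\rceil$. We can choose such weights $F_1,F_2,F_3$ and an integer $N$ with
\[
 2N(1-\tau)+r(F_1+F_2+F_3)=g.
\]
If $A$ is large then $N(1-2\tau)\geq27r$. Our graph consists of three disjoint cycles of length $r$, with edges of
weights $F_1,F_2,F_3$ respectively, a vertex called the hub, vertices $w_1,w_2,\dots$, and $N$ double plain edges.

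To place the double edges, lay $N$ consecutive intervals on the real line, starting at $0$. If the next interval of
length $2\tau$ contains an integer $i$ in its interior, it gives a double edge $w_iw_{i+1}$. Otherwise it lies in some
$[i-1,i]$ and gives a double edge starting at $w_i$, which we call a spoke. There are at least $N(1-2\tau)$ spokes.
Every third spoke among the first $27r$ ends on a cycle, three at each vertex, and its interval is shortened by
$F_j/3$, where $F_j$ is the weight of that cycle. All other spokes end at the hub. The total length is
$2N\tau-r\sum F_j=2N-g$, and this integer is the number of vertices $w_i$.

We check that the weights are admissible. Distribute the numbers $\tau_e$ among the vertices as follows. A double
edge gives $w_i$ the length of its interval inside $[i-1,i]$. A shortened spoke gives the remaining $F_j/3$ to its end
on the cycle. An edge of a cycle gives one half to each end. The hub receives $0$ and every other vertex receives $1$.
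This proves~\eqref{adm} for all $S$ containing the hub, with equality for the whole graph. In particular the genus is
$\sum F_e=g$.

Let $S$ not contain the hub. Let $S'$ be its part on the cycles, and let $S_1,S_2,\dots$ be the connected components of
the rest. Then $\tau(S_i)\leq|S_i|-1$, and $\tau(S')\leq|S'|-1$ if $S'\neq\emptyset$, since $rF_j\geq1$. Suppose that $d$
spokes join $S_i$ to the cycles, with $2\tau d>1$. Then $d\geq2$, and at least $2(d-1)\geq d$ spokes join $S_i$ to the hub.
So $S$ receives more than $1$ from edges leaving it, and~\eqref{adm} holds. If this happens for no $i$, then~\eqref{adm}
follows by adding the inequalities for $S'$ and the $S_i$.

Lemma~\ref{special} applies to the vertices of the cycles and Lemma~\ref{even} to all others. We conclude by
Corollary~\ref{crit}.
\end{proof}

\section{Slopes close to two and three}\label{near}

Here we use loops to move the arcs of the other corners. Put $w=1/(x-y)$, and consider corners with $mF_e<1$ at $r\geq 2$
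finite points $p_e$ of the diagonal. One elementary transformation at each gives the surface $\ff_{r-2}$, in which
$\Delta=\{w=\infty\}$ has square $2-r$. The sections disjoint from $\Delta$ are $w=\sum\rho_e/(x-p_e)$ with
$\sum\rho_e=1$. The corners become $(m,mF_e)$-conditions along the arcs $w=1/(x-p_e)$, at the points $P_e$ of residue $1$.

The loops will replace $w$ by
\begin{equation}\label{subst}
 w'=w-\sum_i\frac{\rho_i}{x-z_i},\qquad\rho_i>0.
\end{equation}
The new surface has the same description, with $\sum\rho_e=1-\sum\rho_i$. Neither the surface nor the points $P_e$
depend on the $z_i$, and no section disjoint from $\Delta$ contains all the $P_e$. The arcs, however, can be given
arbitrary jets transversal to the fibres.

\begin{lemma}\label{crt}
Suppose that at least $r(K+1)+2$ of the $\rho_i$ are equal. Then the corresponding $z_i$ can be chosen so that the sum
in~\eqref{subst} has prescribed expansions modulo $(x-p)^K$ at $r$ given points $p$. They can be taken distinct,
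outside a given finite set, and locally holomorphic in the data.
\end{lemma}
\begin{proof}
These terms add up to $\rho R'/R$, with $R$ monic. By the Chinese remainder theorem it is enough that $R$ lie in a certain
invertible class modulo $\prod(x-p)^{K+1}$. The monic polynomials of the given degree in this class form an affine space
without base points, and we apply Bertini's theorem.
\end{proof}

\begin{lemma}\label{coll}
Let $0<\epsilon<1$ and consider corners of weight $1$ on the diagonal. Each of the following configurations specializes to
a term $\rho/(x-z)$ in~\eqref{subst}, together with an $(l\epsilon,\epsilon)$-condition at the point of $\Delta$ over $z$,
along an arc transversal to $\Delta$:
\begin{enumerate}
\item $l=1$ corner, if $n=2-\epsilon$, with $\rho=1$;
\item $l\geq2$ corners, if $n=2+\epsilon$, with $\rho=l$;
\item $l=2$ corners, if $n=3\pm\epsilon$, with $\rho=3/2$.
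\end{enumerate}
\end{lemma}
\begin{proof}
Take $z=0$. Two elementary transformations along $y=p$ replace $w$ by $w-1/(x-p)$. This gives~(1). In case~(2) put the
corners at the roots $p$ of $x^l-t^l$. There remain points of multiplicity $\epsilon$ at $w'=-(l-1)/(2p)+R(p)$, where $R$ is
holomorphic and comes from the other loops. They collide along the arc $w'=-(l-1)/(2x)+R(x)$.

For~(3), the parabolic conditions of slope $k$ at $(p,p)$ and $(p',p')$ say that $f$ is a form in $(y-p)(x-p')^k$ and
$(y-p')(x-p)^k$ over $\cc[x]$. As $p,p'\to0$, the module spanned by these tends to the one spanned by $x^{k-1}(y-x/k)$ and
$x^{k+1}$. So the limit condition is $v_k\geq k+1$, where $v_k$ is the monomial valuation with $v_k(x)=1$ and
$v_k(y-x/k)=2$. The two inequalities of a corner are, up to fibres, parabolic conditions of slopes $3$ and $k=3\pm1$.
Normalizing by a power of $x$, their limits are $v_3\geq4$ and $v_k\geq3+2\epsilon$. The first says that $f$ is a form in
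$x^2(y-x/3)$ and $x^3(y-x/k)$, and $w-3/(2x)$ is a fibre coordinate of this model. On these two generators $v_k$ takes the
values $3$ and $5$. So the second inequality is the $(2\epsilon,\epsilon)$-condition along $y=x/k$.
\end{proof}

\begin{proposition}\label{two}
Given $A\geq1$, if $g$ is large then $D_n$ is nef for all $n\neq2$ in $[n_+,2+A/g]$.
\end{proposition}
\begin{proof}
Put $\epsilon=|n-2|\leq A/g$. Fix an integer $q\geq6/\gamma$, and then a multiple $V$ of $4$ which is large with respect to
$q$ and $A$.

\smallskip
{\em The graph.} Take a cycle with $V$ vertices, with edges of weights alternately $1/q$ and $1/q^2$, and join opposite
vertices by edges of weight $1-1/q-1/q^2+2/V$. If $\partial$ is the sum of $\tau_e$ over the edges leaving $S$, then
$\tau(S)=|S|(1-1/V)-\partial/2$. For $2\leq|S|\leq V-2$ these edges include four edges of the cycle, or two such edges and two
diameters, so $\partial\geq2$. For $|S|=V-1$ we have $\partial=2-2/V$. Hence the weights are admissible, and they remain so under small
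perturbations preserving their sum.

Attach loops, as evenly as possible, to reach genus $g$. Let $l_v$ be the number of half-edges of loops at $v$, and $\Sigma_v$
the sum of the other three weights at $v$. The numbers
\[
 d_v=m^2\Sigma_v-1-l_v(1-m^2)
\]
add up to $2(gm^2-g+1)=2D_n\cdot\Delta\geq0$. The graph has an odd cycle, so the $\Sigma_v$ can be perturbed freely, subject to
their sum. If $m<1$ we change the weights by $O(1/g)$ so that all $d_v$ are equal, hence non-negative.

\smallskip
{\em The conditions at a vertex.} Fix $v$ and put $l=l_v$. Let $F_1,F_2,F_3$ be the weights close to $1/q$, $1-1/q-1/q^2$ and
$1/q^2$, and put $\mu_e=mF_e$. If $m<1$, apply Lemma~\ref{coll} to each of the $l$ corners of the loops. If $m>1$, apply it to
$7q^2$ pairs and to the group of all remaining corners. Let $l_1,\dots,l_N$ be the sizes of the groups.

We are on $\ff_1$; contract $\Delta$ to a point $O\in\pp^2$. We then deal with curves of degree $1+\delta$ and multiplicity
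$\delta$ at $O$, where $1+2\delta=m^2\Sigma_v+l\epsilon^2$. We have
\begin{equation}\label{delta}
 \delta\geq N\epsilon,
\end{equation}
because $2(\delta-l\epsilon)=d_v$ if $m<1$, while $\delta\geq1/V$ and $N$ is bounded if $m>1$. The number
$\beta=\delta+l\epsilon$ is $O(A/V)$.

No three of $P_1,P_2,P_3,O$ are collinear. Choose affine coordinates $X,Y$ such that $O=(1,1)$ and $P_1,P_2$ are the points at
infinity of the axes. In such coordinates $P_3$ can be any point with $X,Y\neq1$. By Lemma~\ref{crt} with $K=2q^2$, we may assume
that the conditions at $P_1,P_2$ lie along the axes, while the jet at $P_3$ is arbitrary. The first two conditions confine the
exponents to the pentagon $P$ with vertices
\[
 (0,0),\quad(1+\delta-m,0),\quad(1+\delta-\mu_1,\mu_1),\quad(\mu_2,1+\delta-\mu_2),\quad(0,1+\delta-m).
\]
It is close to a triangle whose compression along $(q-1,1)$ is $\nabla(1/q,1/q)$.

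\smallskip
{\em The limit.} Let $G=X^{q-1}Y-1$. Let $P_3$ tend to a general point of $G=0$, so that its condition tends to a given very general
condition in the coordinates of Lemma~\ref{cone}. Only the conditions at $O$ depend on $t$, through the $z_i$, which we keep
distinct from the direction of $G=0$. Let $V_t$ be the space with exponents in $P$ satisfying the conditions at $O$.

If $j\geq\beta$, the conditions on $f$ for $G^jf$ to satisfy them are empty. If $j<\beta$, they define the ideal of a weighted
cluster, whose colength depends only on the multiplicities and proximities~\cite[\S\S4.6--4.7]{Ca}. This ideal contains
$\mathfrak m_O^\beta$, and the polynomials $f$ available realize all jets of order $\beta$, because $\beta\ll1/q$. Thus
Lemma~\ref{cone} applies.

Let $f$ have multiplicity $\nu$ at $O$. Then $G^jf$, as a section on $\ff_1$, vanishes along $\Delta$ to order $b=\nu+j-\delta$, and
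\[
 b\geq0,\qquad \nu\geq\sum_i\max(0,\epsilon-b/l_i).
\]
So $\nu\geq\nu(j)$ for a convex piecewise affine function with at most three breaks, bounded by $\beta$ and zero for $j\geq\beta$.
By~\eqref{delta} its integral is $(\delta^2+l\epsilon^2)/2$. Hence the rows have the lengths of the compression of $P$ along
$(q-1,1)$, diminished by $\nu(j)$. They form a convex polygon of area $m\mu_3/2$ which contains a square of side $1/(3q)$. As
$\mu_3\leq2/q^2\leq\gamma/(3q)$, the third condition fills it by Theorem~\ref{fill}. We conclude by Corollary~\ref{crit}.
\end{proof}

\begin{proposition}\label{three}
There is $\epsilon_0>0$ such that, if $g$ is large, $D_n$ is nef for $0<|n-3|<\epsilon_0$.
\end{proposition}
\begin{proof}
Put $\epsilon=|n-3|$ and $\sigma=\gamma/3$. Fix a large multiple $q$ of $4$, then a large integer $N$, and then a small $\epsilon_0$.
Take a chain of cycles of length $2q$, with edges of weights alternately $F=(1-\sigma)/q$ and $F'=\sigma/q$, in which consecutive
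cycles share a vertex and each vertex lies on $s\leq2$ cycles. Attach between $N$ and $2N$ loops to each vertex. The weights are
admissible, and every large genus occurs.

Fix a vertex. Apply Lemma~\ref{coll} to all its loops if $s=1$, and to all but one if $s=2$. For $s=1$ we get $\pp^1\times\pp^1$.
For $s=2$, two elementary transformations at both ends of the last loop add two terms to~\eqref{subst}, and we are on $\ff_2$. By
Lemma~\ref{crt} we can keep the two arcs of this loop fixed and general, to first order. One more transformation at both ends gives
$\pp^1\times\pp^1$ with two points of multiplicity $\epsilon$.

In both cases, denoting the new fibre coordinate by $y$, the $2s$ points $P_e$ have distinct ordinates. They carry $s$ conditions
of each of the kinds $(m,mF)$ and $(m,mF')$, with arbitrary jets. There are also small conditions $(l_i\epsilon,\epsilon)$ on distinct
fibres, with $l=\sum l_i\leq4N$. The bidegree is $(a,1)$, where $2a=sm^2/q+l\epsilon^2$.

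Put $d=q/(2s)+1$ and $H=1/d$. For small $\epsilon_0$ we have $a-H\geq l\epsilon$. Let $G=0$ be a general curve $x=R(y)$, with $R$
rational of degree $d$, through the $P_e$. We may assume that it misses the small conditions. These are independent on forms of
bidegree $(a-j,1-dj)$, since $a-j\geq l\epsilon$, and their number does not depend on their position. Moving $R$ and the jets, we can
therefore apply Lemma~\ref{cone} and obtain, over the $2s$ points of the curve, conditions along arbitrary arcs. If $1-dj<\epsilon$, a
small condition forces vanishing of order $l_i(\epsilon-1+dj)$ along its fibre. So the rows have length
\[
 1+ad-2dj-dl\max(0,\epsilon-1+dj),\qquad0\leq j\leq H.
\]
This function is concave and non-negative, and its integral is $a-l\epsilon^2/2$.

We now convert all conditions, except one of kind $(m,mF')$, into triangles. If $s=2$, each of these three fills a triangle
$\nabla(w,H)$ by Lemma~\ref{tri}, because $mF\leq H/2$. If $s=1$, the function $b\mapsto m(b-mFb^2)$ is positive and has slope
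$\leq-1$ on $[d,d+1]$, so it takes an integral value $p$ at some $b=1/H'$. The triangle $\nabla(m^2F/H',H')$ has width $m$ after a
shear by $p$, so the $(m,mF)$-condition fills it.

By Lemma~\ref{cut}, applied at the point of each of these conditions, we may subtract the rows of its triangle. What remains is a
convex polygon of area $m^2F'/2$ and height $H$. For large $q$ its base is close to $2\sigma/s$, so it contains a square of side
$H/2$. Since $mF'\leq\gamma H/2$, the last condition fills it by Theorem~\ref{fill}. We conclude by Corollary~\ref{crit}.
\end{proof}

\section{Negative slopes}\label{neg}

In this section $n=-\nu<0$, and corners have size $\nu$ and weight $1$ unless stated otherwise. We write $\|x\|$ for the distance
from $x$ to $\zz$, and put $\epsilon=\|\nu\|$. If a map $f$ of degree $d\geq1$ has contacts $c_1,c_2,c_3$ with the horizontal arcs at
$(0,0)$, $(\infty,\infty)$, $(1,1)$, the Riemann--Hurwitz formula gives
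\begin{equation}\label{rh}
 c_1+c_2+c_3\leq2d+1.
\end{equation}
Equality forces $f$ to be branched only over $0,1,\infty$ and to fix these points, so it holds for countably many $f$.

\begin{lemma}\label{leaf}
If $N\epsilon^2\geq2$, there is $\theta\in[0,1]$ with $\|\theta\|=\|N\epsilon^2\|$ such that $N$ very general corners fill
$T_{N\lfloor\nu\rfloor+\theta}$.
\end{lemma}
\begin{proof}
Write $\nu=k+\mu$ with $k=\lfloor\nu\rfloor$. We first reduce to $k=0$. Let $\Pi=\prod_1^N(x-p_i)$, let $\phi$ be a polynomial with
$\phi'=\Pi^{k-1}R$ and $\deg R<N$, and put the corners at $(p_i,\phi(p_i))$. Since $\deg\phi\leq Nk$, the substitution
$y'=(y-\phi)/\Pi^k$ turns $T_{Nk+\theta}$ into $T_\theta$. The corners become points of multiplicity $\mu$ with ordinates
$-R(p_i)/(k\Pi'(p_i))$, which are arbitrary.

If $\mu\leq1/2$, let $\theta$ be the distance from $N\mu^2$ to $2\zz$. The parallel sides of $T_\theta$ have lengths
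$(N\mu^2\pm\theta)/2$, one of which is an integer. So one diagonal is a primitive vector. Compression along it gives
$\nabla(N\mu^2,1)$, which is filled by Lemma~\ref{tri} and remark~(a).

If $\mu>1/2$, apply this to $1-\mu$ and view the result as an exact set on $\pp^1\times\pp^1$. Perform elementary transformations
at the $N$ points, and also at the parabolic point if $N$ is odd. An even number of general elementary transformations gives back
$\pp^1\times\pp^1$, and we conclude by remark~(b).
\end{proof}

\begin{proposition}\label{far}
Given $\epsilon_0>0$, if $g$ is large then $D_{-\nu}$ is nef whenever $\|\nu\|\geq\epsilon_0$ or
$1/\sqrt g\leq\nu\leq\gamma/2$.
\end{proposition}
\begin{proof}
It is enough to show that $g$ very general corners fill $T_1$. Indeed, replace $p_i,q_i$ by $tp_i,q_i/t$ in
Corollary~\ref{crit}. The corners then specialize to two parabolic conditions of slope $1$, at $(0,\infty)$ and $(\infty,0)$, and these
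are exact.

If $1/\sqrt g\leq\nu\leq\gamma/2$, the corners are points of multiplicity $\nu$ and $T_1$ contains $[0,1/2]^2$. We apply remark~(a) and
Theorem~\ref{fill}.

Let $\epsilon\geq\epsilon_0$. We write $g=N_1+N_2+N_3$ with $N_i=g/3+O(\epsilon_0^{-2})$ and $\sum\|N_i\epsilon^2\|\geq1$. To do so, let
$\sigma\in[-\frac12,\frac12]$ be congruent to $g\epsilon^2-\frac32$ modulo $\zz$. As $\epsilon^2\leq1/4$, for $i=1,2$ we can arrange
$N_i\epsilon^2\equiv\frac12+x_i$ with $|x_i-\sigma/4|\leq1/8$. Put $x_3=\sigma-x_1-x_2$. Then $\sum|x_i|\leq1/2$, as required: this is
clear for $\sigma=\pm1/2$, and follows in general by convexity.

By Lemma~\ref{leaf} the three groups specialize to parabolic conditions along the horizontal arcs at $(0,0)$, $(\infty,\infty)$, $(1,1)$,
with slopes $\lambda_i$ such that $\sum\|\lambda_i\|\geq1$. We add a parabolic condition of slope $1$ at a very general point and check
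Lemma~\ref{par}. For constant maps we use that each slope is at most the sum of the other three. For a non-constant map, the first three
terms add up to at most $\sum c_i-1$, and the fourth is $1$ or $-1$ according as the graph contains the fourth point or not. In the first
case~\eqref{rh} is strict. So the total is at most $2d$.
\end{proof}

For $\nu$ close to a positive integer we use a cycle with chords.

\begin{lemma}\label{cycle}
There is an integer $K\geq2$ such that, for every $\nu>0$, there are an integer $\kappa>-K$ with $h=\nu-\kappa>0$ and a finite set
$U\subset\qq/\zz$ with the following properties. The map $u\mapsto-\kappa u$ is an involution of $U$ without fixed points, and every gap $F$
between consecutive points of $U$ satisfies
\[
 hF\leq\gamma,\qquad h^2F\geq8,\qquad F\geq1/K.
\]
\end{lemma}
\begin{proof}
Fix an integer $h_0$ and an even integer $r$ with $2(h_0+1)/\gamma\leq r\leq h_0^2/16$. For large $\nu$ put
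$\kappa=\lfloor\nu\rfloor-h_0$. The points $(u,-\kappa u)$ with $(\kappa^2-1)u=0$ form a subgroup of $(\rr/\zz)^2$ containing
$(1,-\kappa)/(\kappa^2-1)$ and $(-\kappa,1)/(\kappa^2-1)$, so they become dense. Choose one close to each $(j/r,j/r+1/2)$, for
$0\leq j<r/2$, and let $U$ consist of their coordinates. The gaps lie in $[1/(2r),2/r]$.

For the remaining bounded range of $\nu$, let $-\kappa$ be a fixed large odd integer. Let $U$ consist of the multiples of
$8/(\kappa^2-1)$ which are not fixed. The gaps are $8/(\kappa^2-1)$ or twice this.
\end{proof}

\begin{lemma}\label{chords}
There are $\epsilon_0>0$ and $N_0$ with the following property. Let $0<|\nu-k|<\epsilon_0$ for an integer $k\geq1$, and let $F,F'$ be gaps as in
Lemma~\ref{cycle}. Take the $(h,hF)$-condition at $(0,0)$ along $y=0$, the $(h,hF')$-condition at $(\infty,\infty)$ along $y=\infty$, and
$N\geq N_0$ very general corners in the coordinates $(x,x^\kappa y)$. This set is exact.
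\end{lemma}
\begin{proof}
We first show that, for $0\leq\theta\leq2$ and $N'\geq8/\gamma^2$, the first condition and $K+2N'$ corners fill $T_{Kk+\theta}$.

Let two corners with different arcs move to the same fibre. In a fibre coordinate for which the arcs are $0$ and $\infty$, the orders of
vanishing that they impose on each row add up. Up to a fixed fibre, the limit consists of two points of multiplicity $\epsilon$. We treat
$N'$ pairs in this way.

Let $\Pi=\prod_1^K(x-p_i)$ and let $\chi(x)$ be any polynomial. Since $\kappa+i\neq0$ for $i\geq K$, there are polynomials $\psi$ and $R$ with
$\deg\psi\leq Kk$, $\deg R<K$, $R$ independent of $t$, and
\[
 \kappa\psi+x\psi'=\Pi^{k-1}(x^K+tR),\qquad\psi\equiv-t\chi\Pi^k\pmod{x^K}.
\]
Put the last $K$ corners at $(p_i,\psi(p_i))$. For all small $t$, including $t=0$, their arcs have contact exactly $k$ with $y=\psi$. The
substitution $y'=(y-\psi)/(t\Pi^k)$ turns $T_{Kk+\theta}$ into $T_\theta$, and the arc $y=0$ into $y'=\chi$ modulo $x^K$. It turns these corners
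into points of multiplicity $\epsilon$, which tend to $(p_i,\infty)$ as $t\to0$. Now let $p_i\to\infty$. We get the lower polygon $P$ with rows
\[
 \alpha-\theta j-K\max(0,j-1+\epsilon),\qquad0\leq j\leq1,
\]
of area $h^2F/2+N'\epsilon^2$, where we assume $K\epsilon_0\leq1/2$. The $(h,hF)$-condition is now very general. The pairs specialize to two
$(N'\epsilon,\epsilon)$-conditions at points of a common fibre, and otherwise arbitrary.

Cut off from $P$ the part $i+j\leq\beta$ of area $N'\epsilon^2$, so that $\beta\geq\sqrt{2N'}\epsilon$, and halve it by a horizontal line. Each
half contains a square of side $\frac14\min(1,\beta)\geq\epsilon/\gamma$. The rest of $P$ has area at least $4$, so $\alpha-\beta\geq7/2$ and it
contains a unit square. The three pieces are filled by Theorem~\ref{fill}, and the horizontal cut only requires moving a condition within its
fibre. The assertion follows from Lemma~\ref{cut}.

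Apply it at $(0,0)$ and, by symmetry, at $(\infty,\infty)$. In the coordinates $(x,x^\kappa y)$ we obtain parabolic conditions of slopes
$l+\theta_1$ and $l+\theta_2$ along the horizontal arcs, where $l=\kappa+Kk\geq k$ and $\theta_1,\theta_2\in[0,2]$ are arbitrary. If $N$ is even we
take $\theta_1=\theta_2$ and are done.

If $N$ is odd, one corner remains, and we put it at $(1,1)$. Write $\nu=l_3+\mu$ with $l_3=\lfloor\nu\rfloor$. Let $l_1=l$, and choose
$l_2\in\{l,l+1\}$ so that $l_1+l_2+l_3$ is even. Take the slopes $l_1+\mu$ and $l_2+\mu-\mu^2$, and perform $l_i$ elementary transformations along
the three arcs. All sections then have even square, and this is at least $-1$ by~\eqref{rh} and the triangle inequalities for the $l_i$. So the
surface is $\pp^1\times\pp^1$. The same holds if two of the $l_i$ are raised by one, so the three remaining conditions lie on distinct horizontal
lines. The two parabolic ones confine the exponents to the triangle with vertices $(\mu,0)$, $(0,1)$, $(\mu^2,1)$. It has width $\mu$ and area
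$\mu^2/2$, so it is filled by the third condition, a point of multiplicity $\mu$ in the torus.
\end{proof}

\begin{proposition}\label{close}
There is $\epsilon_0>0$ such that, if $g$ is large, $D_{-\nu}$ is nef whenever $0<|\nu-k|<\epsilon_0$ for an integer $k\geq1$.
\end{proposition}
\begin{proof}
Suppose not, and apply Proposition~\ref{red} to an elliptic curve $E$ with $g-1$ pairs of points $p_i,q_i$ identified. We get an effective
$\qq$-divisor $Z$ of type $(a,1,-\nu)$ on $E\times E$, with corners at $(p_i,q_i)$ and $(q_i,p_i)$, such that $Z^2$ is less than their cost. This
holds for every pointed elliptic curve over $\cc$, hence over the isomorphic field $\kk$.

Take the Tate curve $E=\kk^*/t^\zz$ and its model with vertex set $U\subset\rr/\zz$, as in Lemma~\ref{cycle}. The weights of the edges are the gaps
of $U$. Choose the points with $\val p_i\in U$ and $\val q_i=-\kappa\val p_i$, spread evenly over the orbits of the involution, with very general
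reductions.

The automorphism $(x,y)\mapsto(x,x^{1-\kappa}/y)$ takes $Z$ to a divisor of type $(a',1,h+1)$ with the same square. It takes each corner to a point
reducing to some $C_u\times C_u$, with $u\in U$. We may assume that the linear equivalence class is the one required in Proposition~\ref{red}. For
this, replace $Z$ by $(1-\sigma)Z+\sigma Z'$, where $\sigma>0$ is small, $Z'$ is a suitable divisor of a fixed type $(a'',1,h+1)$ with $a''$ large, and $Z'$
contains the vertical fibres through the corners with multiplicity $\nu$.

Now apply Proposition~\ref{red} with slope $h+1$. The corners of size $\nu$ pass to the reductions. So for some $u$ the square of $Z_u$ is less
than the total cost of these corners and of the two corners of the cycle. After the elementary transformations $y\mapsto y/x$ this is the set of
conditions of Lemma~\ref{chords}. Its points are very general because the involution has no fixed points, and there are at least $N_0$ of them if $g$
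is large. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The inequalities are necessary for nefness. Choose $\epsilon_0\leq\gamma/2$ as in Propositions~\ref{three} and~\ref{close}, and then $A$ as in
Proposition~\ref{posprop}. For large $g$, Propositions~\ref{posprop}, \ref{two} and~\ref{three} show that $D_n$ is nef for all non-integral rational
$n\geq n_+$. Propositions~\ref{far} and~\ref{close} do the same for $n\leq-1/\sqrt g$. These countably many statements hold simultaneously on a very
general curve, and they extend to real $n$ by continuity.

The exchange of the factors sends $D_n$ to a multiple of $D_{1/(gn)}$, and the roots of $D_n\cdot\Delta=gn^2-2gn+1$ are $n_+$ and $1/(gn_+)$. Hence all
classes with $a,b\geq0$, $ab=gc^2$ and $a+b\geq2gc$ are nef. They generate the cone in the statement.

By duality, every irreducible curve $Z$ is numerically $t\Delta+B$, with $t\geq0$ and $B$ in the closed positive cone. If $Z^2<0$, then $Z$ spans an
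extremal ray of the cone of curves outside the positive cone. So it is proportional to $\Delta$, and $Z=\Delta$.
\end{proof}

\section{Examples}\label{exa}

In the first two examples $C$ is very general of genus $g\geq g_0$.

\begin{example}
For every real $a>1$ the class
\[
 af_1+\Bigl(1+\frac g{a-1}\Bigr)f_2-\Delta
\]
is nef, which answers the question of~\cite{FM} for large genus. The case $a=1+\sqrt g$ is the Kouvidakis conjecture. On the other side of the cone, for
$0<b\leq1$ the square zero class
\[
 \Bigl(\frac gb-1\Bigr)f_1-(1-b)f_2+\Delta
\]
is nef if and only if $b\leq g-\sqrt{g^2-g}$. This is the sharp form, for very general curves, of the divisors used by Vojta~\cite{Vo}.
\end{example}

\begin{example}
Every irreducible correspondence on $C$ other than the identity, with degrees $a,b$ and valence $v$, satisfies $ab\geq gv^2$. The negative part of any Zariski
decomposition on $C\times C$ is a multiple of $\Delta$. So a pseudoeffective class of type $(a,b,c)$ has volume
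\[
 2(ab-gc^2)+\frac{\max(0,2gc-a-b)^2}{2g-2}.
\]
\end{example}

\begin{example}
Some hypothesis on the genus and on the moduli is needed. If $C$ is hyperelliptic, in particular if $g=2$, the graph of the hyperelliptic involution has type
$(1,1,-1)$ and self-intersection $2-2g$.
\end{example}

\end{document}
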